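\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\title[Non-compact ancient Gauss curvature flows]{Non-compact ancient flows by powers of the Gauss curvature are translators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, in every dimension and for every $\alpha>0$, a complete non-compact strictly convex ancient solution to the $\alpha$-Gauss curvature flow is a translator. No curvature bound, growth condition or asymptotic condition is assumed. The proof rests on a Liouville theorem for parabolic Monge--Amp\`ere equations which needs no doubling condition. For sub-affine-critical powers, the same theorem shows that Type II singularities of closed solutions have smooth translating blow-up limits.
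\end{abstract}

\maketitle

\section{Introduction}

A smooth family of hypersurfaces $\Sigma_t=\p\Omega_t$, bounding closed convex sets in $\R^{n+1}$, solves the $\alpha$-Gauss curvature flow ($\alpha$-GCF) if it moves with velocity $-K^\alpha\nu$. Here $K$ is the Gauss curvature and $\nu$ is the outward unit normal. All solutions in this paper are smooth and strictly convex, by which we mean $K>0$. A solution is \emph{ancient} if it is defined for $t\in(-\infty,0]$, and it is a \emph{translator} if $\Omega_t=\Omega_0+t\omega$ for some $\omega\in\R^{n+1}$.

Translators are expected to model Type II singularities. For this reason B.~Choi, K.~Choi and Kim determined the growth rate of those in $\R^3$ with $\alpha<\frac14$ \cite{CCK}, and then classified them \cite{CCKe,CCKc}. However, a blow-up limit is a priori only an ancient solution. Hamilton's argument \cite{Ham} makes it a translator when the curvature attains a space-time maximum, and it gives no information otherwise. We show that there are no other non-compact models, whatever the dimension and the power.

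\begin{theorem}[Rigidity]\label{thm-main}
Let $n\ge1$ and $\alpha>0$. Every complete, non-compact, strictly convex ancient solution to the $\alpha$-GCF in $\R^{n+1}$ is a translator.
\end{theorem}

Each classification of translators thus becomes a classification of ancient solutions.

\begin{corollary}\label{cor-list}
Let $\Sigma_t$ be as in Theorem \ref{thm-main}.
\begin{enumerate}[(a)]
\item If $n=1$, it is unique up to rigid motions and parabolic rescalings.
\item If $\alpha>\frac12$, it is asymptotic to a cylinder over a bounded convex domain, and it is the translator of Urbas \cite{Urb} for that domain.
\item If $n=2$ and $\alpha<\frac14$, it is an entire graph with growth rate $|y|^{\frac1{1-2\alpha}}$. Up to rigid motions and rescalings, it belongs to one of the finite-dimensional families constructed in \cite{CCKe}.
\end{enumerate}
\end{corollary}

As in \cite{CCK}, we pass to the Legendre dual. Put
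\[
N=\tfrac1\alpha,\qquad \beta=N-n-2 .
\]
If $\Sigma_t$ is the graph of $u(y,t)$, then the Legendre transform $v(x,t)$ of $u$ satisfies
\begin{equation}\label{eq-dual}
\det D^2v=f(x)\,s^{-N},\qquad s:=-v_t,
\end{equation}
with $f=(1+|x|^2)^{\beta/2}$. The measure $f\,dx$ is doubling only for small $\alpha$. The next theorem replaces doubling by a one-sided condition.

\begin{theorem}[Liouville theorem]\label{thm-liou}
Let $D,Y\subset\R^n$ be open and convex, and let $f>0$ be smooth on $D$. Let $v$ be a smooth solution to \eqref{eq-dual} on $D\times\R$ with $D^2v>0$, $s>0$ and $Dv(D,t)=Y$. Denote its Legendre transform by $u$. Suppose that for some $x_0\in D$ and $C_0,M<\infty$:
\begin{enumerate}[(i)]
\item the sub-level sets of $u(y,t)-x_0\cdot y$ are compact in $Y$ for each $t$;
\item $(x-x_0)\cdot D\log f\le C_0$ on $D$;
\item $s_t\ge0$ and $s\le M$ on $D\times\R$, and $s(x_0,t)\to M$ as $t\to+\infty$.
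\end{enumerate}
Then $s(x_0,t)=M$ for all $t$.
\end{theorem}

\begin{remark}\label{rem-f}
Condition (ii) holds at every $x_0$ for $f=\kappa(1+|a+Lx|^2)^{\beta/2}$, for any $\kappa>0$, vector $a$, matrix $L$ and $\beta\in\R$. No lower bound on $s$ is required.
\end{remark}

The regularity theory in \cite{CCK} was developed for weak limits, because uniform estimates along blow-up sequences were not available. We also supply these estimates.

\begin{theorem}[Type II singularities]\label{thm-II}
Let $0<\alpha<\frac1{n+2}$, and let $\Sigma_t$ be a closed solution with extinction time $T$. Suppose that $t_j\to T$, that $K(\cdot,t_j)$ attains its maximum $K_j$ at $p_j$, and that $(T-t_j)^{\frac n{1+n\alpha}}K_j\to\infty$. Let $\lambda_j$ be the largest principal curvature at $p_j$. Then a subsequence of
\[
\lambda_j\big(\Sigma_{t_j+\tau/(\lambda_jK_j^\alpha)}-p_j\big)
\]
converges locally smoothly to a translating family $\Sigma+\tau\omega$, $\tau\in\R$. For some $k\in\{1,\dots,n\}$, $\Sigma$ is congruent to the graph of $(y',y'')\mapsto U(y',0)$ over $\R^k\times\R^{n-k}$, where $U$ is a smooth entire convex solution to
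\begin{equation}\label{eq-U}
\det D^2U=c\,(1+|D_{y'}U|^2)^{-\beta/2},\qquad c>0 .
\end{equation}
If $k=n$, then $\Sigma$ is a translator for the $\alpha$-GCF. If $n=2$ and $k=1$, it is the product of a line and a translating curve for the power $\frac\alpha{1-\alpha}$.
\end{theorem}

We do not determine which $k$ occurs for given initial data. Theorem \ref{thm-main} also makes no claim about weak solutions with flat sides.

Here is the idea of the proof of Theorem \ref{thm-main}. By the Harnack inequality, the speed increases in time to a limit $s_+$, which is a concave function of the normal. If $s_+$ were infinite, a large cap would be swept out so quickly that its tip would already have been moving fast in the past. Hence $s_+$ is finite, and a tangent plane of $s_+$ provides coordinates in which (iii) holds. At late times $M-s$ is a nonnegative supersolution which is small at one point, so it is small on average over every cap. A conservation law carries this smallness backward in time.

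We close with the earlier work. For curves, Theorem \ref{thm-main} is known for $\alpha=1$ \cite{Wang,BLT}, and for $\alpha\in(\frac12,1]$ by Bourni, Clutterbuck, Nguyen, Stancu, Wei and Wheeler \cite{BCN}. In higher dimensions, Loftin and Tsui \cite{LT} treated the affine power $\alpha=\frac1{n+2}$. B.~Choi, K.~Choi and Daskalopoulos \cite{CCD} treated $\alpha=1$ for solutions contained in a cylinder of bounded cross-section. The arguments of \cite{BCN,CCD} compare the limits at $t=\pm\infty$ by using the uniqueness of the translator over a given domain. This uniqueness fails for $n\ge2$ and $\alpha\le\frac12$ \cite{JW}, and our proof uses no classification of translators. Closed ancient solutions need not be solitons; see \cite{BCN,CCD,CCN,CS}. For curves with $\alpha<\frac13$, Andrews \cite{A02} showed that the isoperimetric ratio generically becomes unbounded.

Theorem \ref{thm-liou} is related to the parabolic Calabi theorem of Guti\'errez and Huang \cite{GH}, where $f=1$ and the speed is bounded on both sides. Its proof adapts the critical density estimate of Caffarelli and Guti\'errez \cite{CG} and Moser's logarithmic estimate. The use of the sets $\{x\cdot Dv\le\ell\}$ in place of sections is borrowed from Collins and Tong \cite{CT}. Approximation from inside by closed solutions follows Andrews \cite{A00}.

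\section{Preliminary}

In this section we fix notation, and we show that a non-compact ancient solution is eternal and has non-decreasing speed.

Let $h(X,t)=\sup_{p\in\Omega_t}X\cdot p$ be the support function, and put $s=-h_t$. Both are $1$-homogeneous in $X$, and $s=K^\alpha$ on $\Sn$. For a non-compact solution, let $\mathcal C_t$ be the recession cone of $\Omega_t$ and let $\mathcal G_t$ be the interior of its polar cone. Since $K>0$, the set $\Omega_t$ contains no line, and the Gauss map is a diffeomorphism onto $\mathcal G_t\cap\Sn$.

Suppose that $e_{n+1}\in\mathcal C_t$. Then no normal is horizontal, so $\Sigma_t$ is the graph of a smooth function $u(\cdot,t)$ over an open convex set $Y_t$. Its Legendre transform is $v(x,t)=h((x,-1),t)$, which is smooth on $D=\{x:(x,-1)\in\mathcal G_t\}$. The map $Dv:D\to Y_t$ is a diffeomorphism. For each $x_0\in D$, the sub-level sets of $u-x_0\cdot y$ are compact in $Y_t$. Since $K^{-1}=(1+|x|^2)^{\frac{n+2}2}\det D^2v$, the flow is \eqref{eq-dual} with $f=(1+|x|^2)^{\beta/2}$.

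We use three known results, together with the avoidance principle.
\begin{enumerate}[(F1)]
\item A closed solution on its maximal interval $[0,T)$ shrinks to a point \cite{Ch85}. With $\gamma=\frac{n\alpha}{1+n\alpha}$, the function $t^\gamma s(X,t)$ is non-decreasing in $t$ \cite{Ch91,A94}. Equivalently, $h$ is concave in $t^{1-\gamma}$.
\item For every $\alpha>0$, a smooth complete non-compact strictly convex hypersurface is the initial value of a smooth complete strictly convex solution defined for all $t>0$ \cite{CDKL}.
\item Let $D^2u>0$ on an open convex set $Y$, and let $\pi$ be a probability measure proportional to $e^{-u/\ell}dy$ on $Y$. Then $\operatorname{Var}_\pi G\le\ell\int u^{ij}G_iG_j\,d\pi$ for every bounded locally Lipschitz function $G$ \cite[Theorem 4.1]{BL}.
\end{enumerate}

\begin{lemma}[Barriers]\label{lem-barrier}
Let $r>0$.
\begin{enumerate}[(a)]
\item For each $T$ there is $a$ with the following property. If the initial body of a closed solution contains the $r$-neighborhood of a segment of length $2a$, then the solution exists on $[0,T]$ and keeps the midpoint of the segment in its interior.
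\item Let $\alpha>1$. If $\Omega_0$ contains the $r$-neighborhood of the ray $[0,\infty)e_{n+1}$, then $Vte_{n+1}\in\Omega_t$ for some $V=V(n,\alpha,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix an integer $m\ge2$, with $(2m-2)\alpha\ge2m-1$ if $\alpha>1$. For $(y,z)\in\R^n\times\R$ and $t<a/V$, put
\[
w=(|z|-a+Vt)_+,\qquad F=|y|^2+w^{2m},\qquad E_t=\{F\le\lambda(t)^2\}.
\]
Here $\lambda_0/2\le\lambda\le\lambda_0$, and $\lambda_0$ is so small that $E_0$ lies in the $r/2$-neighborhood of $\{0\}\times[-a,a]$. On the $C^2$ hypersurface $\p E_t$ we have $c\le|DF|\le C$ and $K\le Cw^{2m-2}$, with constants independent of $a$ and $V$. Its inward normal speed is $(2mVw^{2m-1}-2\lambda\lambda')/|DF|$.

For (a), take $\lambda=\lambda_0(1-t/2T)$. The speed exceeds $K^\alpha$ when $V$ is large, so $E_t$ cannot touch the solution from inside. Choose $a>VT$.

For (b), take $\lambda=\lambda_0$. For large $V$ the speed exceeds $K^\alpha$ where $w>0$. Contact where $w=0$ is impossible, because $K=0$ there. Apply this to the segments $[0,2a]e_{n+1}$ and let $a\to\infty$.
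\end{proof}

\begin{proposition}\label{prop-approx}
Let $\Omega_t$, $0<t\le T$, be a non-compact solution which converges locally to $\Omega_0$ as $t\to0$. Let $\Omega^i$ be smooth strictly convex compact bodies increasing to $\operatorname{int}\Omega_0$, and let $h^i$ be the support functions of their flows. Then $\mathcal C_t=\mathcal C_0$, and $h^i\to h$ on $\mathcal G_0\times(0,T]$. In particular, the solution is determined by $\Omega_0$, and $t^\gamma s$ is non-decreasing.
\end{proposition}

\begin{proof}
By avoidance, $\Omega^i_t\subset\Omega_t\subset\Omega_0$. We may assume $B_r\subset\Omega_0$. Fix $\lambda\in(1,2)$. For $p\in\Omega_0$, the set $\lambda\Omega_0$ contains the $\frac{r(\lambda-1)}2$-neighborhood of the segment with endpoints $p\pm\frac{\lambda-1}2p$. Hence, if $R$ is large and then $i$ is large, Lemma \ref{lem-barrier}(a) applies to $\lambda\Omega^i$ at every $p\in\Omega_0\cap\p B_R$. Moreover, $\Omega_0\cap\overline B_R\subset\operatorname{int}\lambda\Omega^i$ for large $i$.

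The flow of $\lambda\Omega^i$ is $\lambda\Omega^i_{t/\lambda^{1+n\alpha}}$. For $t\le T$ it contains $\Omega_t\cap\p B_R$ in its interior. By the strong maximum principle, it contains $\Omega_t\cap\overline B_R$. Let $\hat h=\lim h^i\le h$. Sending $R\to\infty$ gives
\[
h(X,t)\le\lambda\hat h(X,t/\lambda^{1+n\alpha}).
\]
For $X\in\mathcal G_0$, the function $\hat h(X,\cdot)$ is finite and concave in $t^{1-\gamma}$ by (F1), so it is continuous. Letting $\lambda\to1$ we get $h=\hat h$.

Finally, if $e\in\mathcal C_0$, then $\Omega^i_t+be\subset\Omega_t$ for all $b\ge0$ by avoidance. So $\mathcal C_0\subset\mathcal C_t$, and the reverse inclusion is clear.
\end{proof}

Now let $\Omega_t$ be as in Theorem \ref{thm-main}. By (F2) and Proposition \ref{prop-approx}, it extends smoothly to all $t\in\R$, and the cones $\mathcal C$ and $\mathcal G$ do not depend on $t$. Moving the initial time in Proposition \ref{prop-approx} to $-\infty$, we obtain
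\begin{equation}\label{eq-harnack}
s_t\ge0\quad\text{on }\mathcal G\times\R .
\end{equation}
Therefore the \emph{terminal speed}
\[
s_+(X)=\lim_{t\to\infty}s(X,t)=\lim_{t\to\infty}\frac{-h(X,t)}t\in(0,\infty]
\]
exists. It is $1$-homogeneous and concave on $\mathcal G$. Being positive and concave, it is finite on all of $\mathcal G$ as soon as it is finite at one point.

\section{Terminal speed and rigidity}

This section contains the proofs of Theorems \ref{thm-main} and \ref{thm-liou}. We begin with the step which uses ancientness to bound the speed in the future. Non-ancient solutions need not satisfy such a bound.

\begin{theorem}\label{thm-finite}
A solution as in Theorem \ref{thm-main} has $s_+<\infty$ on $\mathcal G$.
\end{theorem}

\begin{proof}
The cone $\mathcal C$ meets $-\mathcal G$. Otherwise, separating these two cones would give a nonzero vector of $\mathcal C$ having nonpositive inner product with itself. So we may choose coordinates with $e_{n+1}\in\mathcal C$ and $0\in D$. Let $z(t)=\min u(\cdot,t)=-v(0,t)$, normalized by $z(0)=0$. It suffices to show that $z(t)/t$ is bounded as $t\to\infty$.

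For $\alpha>1$ this follows from Lemma \ref{lem-barrier}(b). Let $\alpha\le1$, and suppose that $z(t)/t\to\infty$. Below, constants may depend on the solution, but not on the large parameter $\tau$ or on the small parameter $\e$.

Let $y_0$ be the minimum point of $u(\cdot,-\tau)$, and define
\begin{gather*}
H=z(\tau)-z(-\tau),\qquad Q=\{y:u(y,-\tau)\le z(\tau)\},\\
S=\{x:|x\cdot(y-y_0)|\le H\text{ for all }y\in Q\}.
\end{gather*}
Then $H/\tau\to\infty$. Since $\Omega_0\subset\Omega_{-\tau}$, the set $Q$ contains a fixed ball. By \eqref{eq-harnack}, $v(x,-\tau)\le v(x,0)+\tau s(x,0)\le C\tau$ on a fixed ball about $0$. Hence $Q\subset B_{CH}$, and so $B_c\subset S$. We write $\|\cdot\|$ for the norm with unit ball $S$, and $d\mu=f\,dx$.

\smallskip
\emph{Step 1: the measure $\mu(S)$ is large.} Choose a centered ellipsoid $E'$ such that $\frac12(Q+y_0)$ contains a translate of $E'$ and lies in a translate of $nE'$. The set $\Omega_{-\tau}$ contains $\frac12(Q+y_0)\times[z(\tau)-\frac H2,z(\tau)]$. So it contains a translate of the ellipsoid $E$ with horizontal section $E'$ and vertical semi-axis $H/4$, centered at height $z(\tau)-H/4$. We have
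\[
|E|\ge cH|Q|,\qquad h_E(x,-1)\ge cH(1+\|x\|).
\]
The flow $E_t$ of this ellipsoid shrinks to its center, by symmetry. The center is not in $\Omega_\tau$, so this flow lives for time at most $2\tau$.

Let $\sigma=1/K$ on $\p E_t$, viewed as a function of the normal. By the monotonicity of mixed volumes, $\int_{\Sn}h_E\sigma\le(n+1)|E|$. H\"older's inequality then gives
\[
-\frac d{dt}|E_t|=\int_{\Sn}\sigma^{1-\alpha}\le\big((n+1)|E|\big)^{1-\alpha}\Big(\int_{\Sn}h_E^{1-N}\Big)^{\alpha}.
\]
Integrating in time and using $N\ge1$, we find
\[
|E|\le C\tau^N\int_{\Sn}h_E^{1-N}=2C\tau^N\int_{\R^n}h_E(x,-1)^{1-N}d\mu
\le C\tau^NH^{1-N}\int_{\R^n}(1+\|x\|)^{1-N}d\mu .
\]
On $S\setminus\frac12S$ we have $|x|\ge c$, so $f(2^kx)\le C2^{k\beta}f(x)$ there. Since $n+\beta+1-N=-1$, the shell $2^k(S\setminus\frac12S)$ contributes at most $C2^{-k}\mu(S)$ to the last integral. Therefore
\begin{equation}\label{eq-muS}
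\mu(S)\ge c\,(H/\tau)^N|Q| .
\end{equation}
In particular $\mu(S)\to\infty$ as $\tau\to\infty$.

Fix $\e\in(0,1)$. For $|x|\ge1/\e$ we have $f(\e x)\ge c\e^\beta f(x)$. Thus, for large $\tau$,
\begin{equation}\label{eq-mueS}
\mu(\e S)\ge c\e^{n+\beta}\mu(S\setminus B_{1/\e})\ge c\e^{N-2}\mu(S).
\end{equation}

\smallskip
\emph{Step 2: the tip was already fast.} Let $\|x\|<1$. By convexity, the function $x\cdot(y-y_0)-u(y,-\tau)+u(y_0,-\tau)$ is negative for $y\notin Q$. It is at most $H\|x\|$ on $Q$. Hence $x\in D$, and
\[
Dv(x,-\tau)\in Q,\qquad v(x,-\tau)\le v(0,-\tau)+x\cdot y_0+H\|x\| .
\]
The first property and \eqref{eq-dual} give $\int_{\e S}s(\cdot,-\tau)^{-N}d\mu\le|Q|$. Denote the $\mu$-average over $\e S$ by $\langle\cdot\rangle$. By Jensen's inequality, \eqref{eq-muS} and \eqref{eq-mueS},
\[
\langle s(\cdot,-\tau)\rangle\ge\big(\mu(\e S)/|Q|\big)^\alpha\ge c\e^{1-2\alpha}H/\tau .
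\]
Both $\mu$ and $S$ are even, so $\langle x\rangle=0$. Convexity and \eqref{eq-harnack} now yield
\[
v(0,0)\le\langle v(\cdot,0)\rangle\le\langle v(\cdot,-\tau)\rangle-\tau\langle s(\cdot,-\tau)\rangle\le v(0,-\tau)+\e H-c\e^{1-2\alpha}H .
\]
On the other hand, $v(0,-\tau)-v(0,0)\le\tau s(0,0)=o(H)$. Choosing $\e$ with $c\e^{1-2\alpha}\ge2\e$ and letting $\tau\to\infty$, we reach a contradiction.
\end{proof}

We turn to the setting of Theorem \ref{thm-liou}. After translating $x$, rescaling $t$ and multiplying $f$ by a constant, we may assume $x_0=0$ and $M=1$. Until the end of that proof, constants depend only on $n,\alpha,C_0$. Put
\[
g=1-s,\qquad\rho=s^N .
\]
Note that $C^{-1}g\le1-\rho\le Cg$. We regard functions of $x$ also as functions of $y=Dv(x,t)$, so that $u_t=s$. We write $|\nabla\chi|^2=u^{ij}\chi_{y_i}\chi_{y_j}$.

Differentiating \eqref{eq-dual} in $t$ at fixed $x$ gives $s_t=\alpha s\,v^{ij}s_{x_ix_j}$. Hence (iii) implies
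\begin{equation}\label{eq-super}
\p_{y_i}(u^{ij}g_{y_j})=v^{ij}g_{x_ix_j}\le0 .
\end{equation}
Next, $\rho=f(Du)\det D^2u$, and the cofactor matrix of $D^2u$ is divergence free. So the symmetric operator $\mathcal D\chi:=\p_{y_i}(\rho u^{ij}\chi_{y_j})$ can be written as
\[
\mathcal D\chi=\rho\big(u^{ij}\chi_{y_iy_j}+(D\log f)(Du)\cdot D_y\chi\big).
\]
Taking $\chi=u_t$ and $\chi=u$, we obtain
\begin{equation}\label{eq-cons}
\p_t\rho\big|_y=-\mathcal Dg,\qquad\mathcal Du=\rho\,(n+x\cdot D\log f)\le C\rho .
\end{equation}
For $\ell>0$ define
\[
Z(t)=\int_Ye^{-u/\ell}dy,\qquad I(t)=\int_Y(1-\rho)e^{-u/\ell}dy .
\]
These integrals are finite by (i).

\begin{lemma}[Smallness on average]\label{lem-small}
There is $\eta_0>0$ such that if $0<\eta\le\eta_0$ and $g(0,t_1)\le\eta/2$ at the point $x=0$, then
\[
I(t_1)\le C|\log\eta|^{-2}Z(t_1)\quad\text{for every }\ell>0 .
\]
\end{lemma}

\begin{proof}
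We work at time $t_1$. After translating $y$ and adding a constant, we may assume $u\ge u(0)=0$ and $v\ge v(0)=0$. Let $d\pi=Z^{-1}e^{-u/\ell}dy$.

\smallskip
\emph{Step 1: $\pi\{g\le\eta\}\ge c$.} Let $\varphi=x\cdot Dv=v+u(Dv)$. By (i), the set $B=\{\varphi\le\ell\}$ is compact in $D$. Put
\[
\zeta=\eta(1-\varphi/\ell)-g,\qquad P=\tfrac\eta{8\ell}\{u\le\ell\}.
\]
For $x\in B$ and $p\in P$, the inequality $x\cdot y\le v(x)+u(y)$ gives $p\cdot x\le\eta/4$. Also $\zeta(0)\ge\eta/2$. So the maximum of $\zeta+p\cdot x$ over $B$ is attained at a point where $\zeta>0$, and therefore where $\varphi<\ell$ and $g<\eta$. Let $\Gamma$ be the set of these maximum points, for all $p\in P$.

On $\Gamma$ we have $D^2\zeta\le0$ and $x\cdot D\zeta=-p\cdot x\ge-\eta/4$. Since $x\cdot D\varphi\ge0$, it follows that
\[
x\cdot Ds=x\cdot D\zeta+\tfrac\eta\ell\,x\cdot D\varphi\ge-\eta/4\quad\text{on }\Gamma .
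\]
As $s\ge\frac12$ on $\Gamma$, equation \eqref{eq-dual} and (ii) give
\[
v^{ij}\varphi_{ij}=2n+x\cdot D\log f-N\,\frac{x\cdot Ds}s\le C\quad\text{on }\Gamma .
\]
By \eqref{eq-super}, $-v^{ij}\zeta_{ij}\le C\eta/\ell$ on $\Gamma$. Hence $\det(-D^2\zeta)\le(C\eta/\ell)^n\det D^2v$ there. Since $-D\zeta(\Gamma)\supset P$, the area formula yields
\[
|\{u\le\ell\}|\le C|Dv(\Gamma)|\le C|\{u\le\ell,\ g\le\eta\}| .
\]
By convexity $|\{u\le k\ell\}|\le k^n|\{u\le\ell\}|$ for $k\ge1$, so $Z\le C|\{u\le\ell\}|$. Step 1 follows.

\smallskip
\emph{Step 2: the logarithmic estimate.} Multiply the inequality in \eqref{eq-cons} by $(e^{-u/\ell}-\e)_+$, integrate by parts, and let $\e\to0$. This gives
\begin{equation}\label{eq-gradu}
\int\rho|\nabla u|^2d\pi\le C\ell .
\end{equation}
Let $G=\min\{\log(g+\eta),\log\frac12\}$. Test \eqref{eq-super} with $(\frac1{g+\eta}-2)_+\chi^2$, where $\chi=(e^{-u/2\ell}-\e)_+$. We obtain
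\[
\int|\nabla G|^2\chi^2dy\le4\int_{\{g<1/2\}}|\nabla\chi|^2dy .
\]
On $\{g<\frac12\}$ we have $\rho\ge2^{-N}$. Letting $\e\to0$ and using \eqref{eq-gradu}, we find $\int|\nabla G|^2d\pi\le C/\ell$. Thus $\operatorname{Var}_\pi G\le C$ by (F3).

By Step 1, $G\le\log2\eta$ on a set of $\pi$-measure at least $c$. So $\int G\,d\pi\le\log\eta+C$. Chebyshev's inequality now gives $\pi\{g\ge\sqrt\eta\}\le C|\log\eta|^{-2}$ for small $\eta$. Since $1-\rho\le Cg\le C$, the lemma follows.
\end{proof}

\begin{lemma}[Backward propagation]\label{lem-back}
For $t\le t_1$ we have $I(t)\le e^{C(t_1-t)/\ell}I(t_1)$.
\end{lemma}

\begin{proof}
Let $\Phi_k(r)=e^{-r/\ell}-e^{-k}(1+k-r/\ell)$ for $r\le k\ell$, and $\Phi_k(r)=0$ otherwise. This function is convex and locally $C^{1,1}$. It satisfies $0\le\Phi_k\le e^{-r/\ell}$ and $0\le-\Phi_k'\le e^{-r/\ell}/\ell$. The function $\Phi_k(u)$ has compact support in $Y$, so \eqref{eq-cons} gives
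\begin{align*}
\frac d{dt}\int(1-\rho)\Phi_k(u)\,dy
&=\int g\big(\rho\Phi_k''|\nabla u|^2+\Phi_k'\,\mathcal Du\big)dy+\int(1-\rho)s\Phi_k'\,dy\\
&\ge-\frac C\ell I(t).
\end{align*}
Integrate in time, let $k\to\infty$, and apply Gronwall's lemma.
\end{proof}

We can now prove the first three results of the introduction.

\begin{proof}[Proof of Theorem \ref{thm-liou}]
By time translation, it suffices to rule out $m:=s(0,0)<1$. Choose $A\ge1$ with $2^ne^{-(1-m)A/2}\le\frac14$. Let $\eta$ be small, to be fixed in terms of $A$. By (iii) there is $t_1>0$ with $g(0,t_1)\le\eta/2$. Normalize $u(\cdot,t_1)\ge u(0,t_1)=0$, take $\ell=t_1$, and set $t_*=t_1-A\ell\le0$.

Consider $W(t)=e^{(t-t_1)/\ell}Z(t)$. For $t\le t_1$,
\[
W'(t)=\frac{e^{(t-t_1)/\ell}}\ell\int ge^{-u/\ell}dy\le\frac C\ell I(t).
\]
Lemmas \ref{lem-small} and \ref{lem-back} therefore give
\begin{equation}\label{eq-Wlow}
W(t_*)\ge\big(1-CAe^{CA}|\log\eta|^{-2}\big)Z(t_1)\ge\tfrac34Z(t_1),
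\end{equation}
once $\eta$ is small enough.

To bound $W(t_*)$ from above, write it as $\int e^{-\tilde u/\ell}dy$ with $\tilde u=u(\cdot,t_*)+A\ell$. Since $u_t\le1$, we have $\tilde u\ge u(\cdot,t_1)$. Since $s(0,t)\le m$ for $t\le0$ and $s\le1$, we also have
\[
\min u(\cdot,t_*)=-v(0,t_*)\ge-t_1-mA\ell .
\]
Thus $\tilde u\ge(1-m)A\ell-\ell$. Average these two lower bounds for $\tilde u$, and use $u(y,t_1)\ge2u(y/2,t_1)$. This gives
\[
W(t_*)\le e^{\frac12-\frac{(1-m)A}2}\int e^{-u(y,t_1)/2\ell}dy\le2^ne^{\frac12-\frac{(1-m)A}2}Z(t_1)\le\tfrac{\sqrt e}4Z(t_1),
\]
which contradicts \eqref{eq-Wlow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Fix $X_0\in\mathcal G$. By Theorem \ref{thm-finite}, $s_+$ is finite, concave and $1$-homogeneous. So there is a vector $\omega_0$ with $0<s_+(X)\le-\omega_0\cdot X$ on $\mathcal G$, and with equality at $X_0$. In particular $\omega_0\in\mathcal C\setminus\{0\}$.

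Rotate so that $\omega_0=Me_{n+1}$, and scale $X_0$ so that $X_0=(x_0,-1)$. In the graph representation of Section 2, we then have $s\le M$ on $D\times\R$ and $s(x_0,t)\to M$. As $v(\cdot,t)-v(\cdot,0)$ is bounded, $Y_t$ does not depend on $t$. By \eqref{eq-harnack} and Remark \ref{rem-f}, Theorem \ref{thm-liou} applies. Hence $s(X_0,t)=s_+(X_0)$ for all $t$.

Since $X_0$ was arbitrary, $h(X,t)=h(X,0)-ts_+(X)$ on $\mathcal G\times\R$. This function is convex in $X$ for every $t\in\R$, so $s_+$ is linear. Writing $s_+(X)=-\omega\cdot X$, we conclude that $\Omega_t=\Omega_0+t\omega$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-list}]
For $n=1$, a translator of unit speed is the graph of a maximal solution to $u''=(1+u'^2)^{-\beta/2}$. This solution is unique up to translations, which proves (a). Part (b) follows from \cite{Urb}. Part (c) follows from \cite[Theorem 1.1]{CCK} and the classification in \cite{CCKc}.
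\end{proof}

\section{Type II singularities}

In this section $\alpha<\frac1{n+2}$, so that $\beta>0$. We consider a closed solution on $[0,T)$ which shrinks to the origin. Constants depend only on $n$ and $\alpha$ unless stated otherwise, and $a\approx b$ means $cb\le a\le Cb$. The first lemma holds however eccentric the solution becomes.

\begin{lemma}\label{lem-speed}
For $t\in[T/2,T)$ and $\theta\in\Sn$,
\[
(T-t)\,s(\theta,t)\approx h(\theta,t)\approx h(-\theta,t).
\]
\end{lemma}

\begin{proof}
Fix $t_0\in[0,T)$ and let $t=(t_0+T)/2$. Choose $A\in GL(n+1)$ such that $A\Omega_{t_0}$ lies between concentric balls of radii $1$ and $n+1$. The support function of $A\Omega$ is $h(A^TX)$. When $1/K$ is extended with homogeneity $-n-2$, it transforms by composition with $A^T$ and multiplication by $(\det A)^2$.

Hence, in a suitable time variable $\tau$ proportional to the time elapsed since $t_0$, the image flow has speed $\psi K^\alpha$, where
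\[
\psi(X)=\big(|A^TX|/\|A\|\big)^{\alpha\beta}.
\]
We have $\psi\le1$ on $\Sn$. Comparison with the inner ball shows that the extinction time in $\tau$ is at least $\frac12$. So $t$ corresponds to some $\tau_1\ge\frac14$.

Fix $\theta\in\Sn$. For $\xi\perp\theta$, let $w(\xi,\tau)$ be the support function of the image flow at $\theta+\xi$, measured from the center of the balls. It is $(n+1)$-Lipschitz in $\xi$, and
\[
-w_\tau=\psi(\theta+\xi)(\det D^2w)^{-\alpha}.
\]
There is a unit vector $e$ with $\psi(X)\ge|e\cdot X|^{\alpha\beta}$. Denote averages over $\{|\xi|\le\e\}$ by $\langle\cdot\rangle$, where $\e\le1$. Then H\"older's inequality gives
\[
\langle-w_\tau\rangle\ge\langle\psi^{\frac1{1+\alpha}}\rangle^{1+\alpha}\langle\det D^2w\rangle^{-\alpha}\ge c\e^{\alpha\beta+n\alpha}=c\e^{1-2\alpha}.
\]
Consequently, for a suitable small $\e$,
\[
w(0,\tau_1)\le\langle w(\cdot,\tau_1)\rangle\le w(0,0)+(n+1)\e-c\e^{1-2\alpha}\le w(0,0)-c .
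\]
In the original coordinates this says that, for every $\theta$,
\begin{equation}\label{eq-drop}
h(\theta,t_0)-h(\theta,t)\ge c\big(h(\theta,t_0)+h(-\theta,t_0)\big).
\end{equation}
Since $h>0$, we get $h(\theta,t_0)\approx h(-\theta,t_0)$.

Now apply (F1) with initial time $t_0$. The left side of \eqref{eq-drop} is at most $C(T-t)s(\theta,t)$, which gives the lower bound on $s$. For the upper bound, $h(\theta,t)=\int_t^Ts\ge\frac12(T-t)s(\theta,t)$.
\end{proof}

If $f$ is as in Remark \ref{rem-f} with $\beta>0$, then $f$ is a positive power of a quadratic polynomial. So $f\,dx$ is doubling, with a constant depending only on $n$ and $\beta$. We use the following standard consequences of Caffarelli's theory \cite{C91,C92}; see also \cite[Theorem 3.4]{CCK}.

\begin{lemma}[Caffarelli]\label{lem-caf}
Let $v$ be convex on $\R^n$ with $\min v=v(x_0)=0$, and let $S_\ell=\{v\le\ell\}$. Suppose that $S_H$ is compact and that $\det D^2v\approx f$ on $S_H$, with $f$ as above. Then for each $\ell\in(0,H]$ there is a positive symmetric matrix $L_\ell$ such that
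\begin{gather*}
L_\ell B_1\subset S_\ell-x_0\subset CL_\ell B_1,\qquad|S_\ell|\int_{S_\ell}f\approx\ell^n,\\
2(S_{\ell/C}-x_0)\subset S_\ell-x_0 .
\end{gather*}
If the hypothesis holds for all $H$, then $v$ grows superlinearly.
\end{lemma}

We also need a parabolic form of Pogorelov's estimate; compare \cite{GH}.

\begin{lemma}\label{lem-pog}
Let $v$ be a smooth solution to \eqref{eq-dual}, with $D^2v>0$, near a compact set $P=\{v\le\ell,\ t\le t_0\}$. Suppose that $s$, $1/s$, $|v|$, $|Dv|$, $|\ell|$ and $\|\log f\|_{C^2}$ are at most $\Lambda$ on $P$. Then $(\ell-v)|D^2v|\le C(n,\alpha,\Lambda)$ on $P$.
\end{lemma}

\begin{proof}
Let $\mathcal P=v^{ij}\p_{ij}-\frac Ns\p_t$. Then
\[
\mathcal Pv=n+N,\qquad\mathcal Pv_1=(\log f)_1,\qquad\mathcal Pv_{11}\ge v^{ik}v^{jl}v_{1ij}v_{1kl}+(\log f)_{11}.
\]
Consider a maximum point of $\Psi=\log(\ell-v)+\log v_{11}+\frac12v_1^2$. After a linear change of variables preserving $\p_1$, the matrix $D^2v$ is diagonal there. For $i\ge2$ we then have $v_{11i}/v_{11}=v_i/(\ell-v)$, and the corresponding terms cancel in $\mathcal P\Psi$. Thus
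\[
0\ge\mathcal P\Psi\ge v_{11}-C-\frac C{\ell-v}-\frac C{v_{11}}-\frac C{v_{11}(\ell-v)^2}.
\]
This bounds $(\ell-v)v_{11}$, and the direction $e_1$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-II}]
Let $r_j$ and $R_j$ be the minimum and maximum of $h(\cdot,t_j)$ on $\Sn$, and put $s_j=K_j^\alpha$. By Lemma \ref{lem-speed}, $s_j\approx R_j/(T-t_j)$, and $h\approx R_j$ at the normal of $p_j$. Comparison with $B_{r_j}$ gives $T-t_j\ge cr_j^{1+n\alpha}$. So the hypothesis implies $R_j/r_j\to\infty$.

\smallskip
\emph{Step 1: the scale.} Rotate so that $p_j=-H_je_{n+1}$; these rotations converge along a subsequence. Then $H_j\approx R_j$, and the normal at $p_j$ is parallel to $(x_j,-1)$ with $|x_j|\le C$. Define
\[
v_j(x,t)=h((x,-1),t)-H_j,\qquad S_\ell=\{v_j(\cdot,t_j)\le\ell\}.
\]
The function $v_j$ solves \eqref{eq-dual}. At time $t_j$ it has minimum $0$ at $x_j$, and its sub-level sets are compact. Lemma \ref{lem-speed} gives $|\p_t\log h|\le C/(T-t)$, and hence
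\begin{equation}\label{eq-sj}
-\p_tv_j\approx s_j\quad\text{on }S_{H_j}\times\{|t-t_j|\le\tfrac12(T-t_j)\}.
\end{equation}

Let $e\in\Sn$ satisfy $h(e,t_j)=r_j$. Then $h(-e,t_j)\le Cr_j$, so $|e\cdot e_{n+1}|\le Cr_j/H_j$. For a small constant $c$, the vector $(x_j,-1)+c(H_j/r_j)e$ is therefore a positive multiple of some $(x,-1)$ with $x\in S_{H_j}$. Thus $\operatorname{diam}S_{H_j}\ge cH_j/r_j$ for large $j$. By convexity, $\operatorname{diam}S_\ell\ge c\ell/r_j$ for $\ell\le H_j$. So we can choose $\ell_j$ with
\[
\operatorname{diam}S_{\ell_j}=1,\qquad\ell_j\le Cr_j=o(H_j).
\]

\emph{Step 2: the limit.} Let $L_j$ be the matrix given by Lemma \ref{lem-caf} for $S_{\ell_j}$. Then $\|L_j\|\approx1$. Put
\[
w_j(\xi,\tau)=\ell_j^{-1}v_j(x_j+L_j\xi,\ t_j+\ell_j\tau/s_j).
\]
This function solves \eqref{eq-dual} with $f_j=\kappa_j(1+|x_j+L_j\xi|^2)^{\beta/2}$, and $\kappa_j\approx1$ by Lemma \ref{lem-caf}.

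Since $H_j/\ell_j\to\infty$, Lemma \ref{lem-caf} and \eqref{eq-sj} give the following on each compact subset of $\R^n\times\R$, for large $j$. The functions $w_j$ are uniformly bounded, $-\p_\tau w_j\approx1$, and $w_j(\xi,0)\ge c|\xi|-C$. By Lemma \ref{lem-pog} and the equation, $D^2w_j$ is locally bounded above and below.

The equation $\p_\tau w_j=-f_j^\alpha(\det D^2w_j)^{-\alpha}$ is then concave and locally uniformly parabolic. By the Evans--Krylov and Schauder estimates, a subsequence of $w_j$ converges locally smoothly to some $w$. We may assume that $x_j\to a$, $\kappa_j\to\kappa$ and $L_j\to L\ne0$.

The limit solves \eqref{eq-dual} on $\R^n\times\R$ with $f$ as in Remark \ref{rem-f}. It satisfies $-w_\tau\approx1$. It is concave in $\tau$ by (F1), and superlinear in $\xi$ by Lemma \ref{lem-caf}. The function $\lim_{\tau\to\infty}(-w_\tau)$ is concave and bounded on $\R^n$, so it is a constant $M$. Theorem \ref{thm-liou} applies at every point, and gives
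\[
w=w_0(\xi)-M\tau .
\]

\emph{Step 3: the hypersurfaces.} The lower part of $\ell_j^{-1}(\Sigma_{t_j+\ell_j\tau/s_j}-p_j)$ is the graph of $x_j\cdot y+w_j^*(L_jy,\tau)$, where $*$ denotes the Legendre transform. These functions converge locally smoothly on $\R^n\times\R$ to
\[
a\cdot y+w_0^*(Ly)+M\tau .
\]
The enclosed bodies contain the points $(H_j/\ell_j)e_{n+1}$, so their upper parts leave every compact set. As $L\ne0$, the numbers $\lambda_j\ell_j$ have a positive finite limit. This proves the stated convergence.

Choose coordinates with $L=\operatorname{diag}(L',0)$, where $L'$ is an invertible $k\times k$ matrix. Put $b=(1+|a''|^2)^{1/2}$ and
\[
U(y)=b^{-1}\big(a'\cdot y'+w_0^*(L'y',y'')\big).
\]
At $\xi=Dw_0^*(L'y',y'')$ we have $1+|a+L\xi|^2=b^2(1+|D_{y'}U|^2)$. Hence $U$ solves \eqref{eq-U}. The limit at $\tau=0$ is the graph of $a''\cdot y''+bU(y',0)$. A rotation in the variables $(y'',y_{n+1})$ carries it to the graph of $U(y',0)$. The dilation by $\lim\lambda_j\ell_j$ changes only the constant in \eqref{eq-U}. For $k=n$, equation \eqref{eq-U} is the translator equation.

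Finally let $n=2$ and $k=1$. We argue as Jin and Xiong do in \cite{JX}. The function $V=U^*$ is entire and solves $\det D^2V=c^{-1}(1+x_1^2)^{\beta/2}$. Differentiating twice in $x_2$ gives $V^{ij}(1/V_{22})_{ij}=0$. The supremum of the density over any convex body is comparable to its average. So the Harnack inequality of \cite{CG} applies, and the positive solution $1/V_{22}$ is constant.

The equation then forces $V=V_0(x_1)+c_1(x_2-c_2x_1-c_3)^2$, where $V_0''$ is a multiple of $(1+x_1^2)^{\beta/2}$. Thus $\phi=U(\cdot,0)=V_0^*$ solves $\phi''=c_4(1+\phi'^2)^{2-\frac1{2\alpha}}$. This is the equation of a translating curve for the power $\frac\alpha{1-\alpha}$.
\end{proof}

\end{document}
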